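\documentclass[a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem*{remark}{Remark}
\theoremstyle{plain}
\newtheorem*{Theorem}{Main Theorem}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\val}{val}
\newcommand{\step}[1]{\par\smallskip\textbf{#1}}

\title[Hubbard Trees for entire functions]{Hubbard Trees\\ for post-singularly finite entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify all post-singularly finite transcendental entire functions by abstract Hubbard Trees, with no restriction on growth, tracts or local degrees. More generally, every abstract Hubbard Tree is realized by an essentially unique post-singularly finite holomorphic map, whose domain is the plane or a disk according to the conformal type of the tree. The proof also shows that the Levy cycle criterion holds without any assumption on the type.

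We then determine which of these entire functions have a Hubbard Tree that is invariant as a set: exactly those whose Homotopy Hubbard Tree avoids the logarithmic singularities. In particular, asymptotic values are the only obstacle, as expected by Pfrang, Rothgang and Schleicher.
\end{abstract}

\maketitle

\section{Introduction}

This paper extends the classification of post-critically finite polynomials by Hubbard Trees to all post-singularly finite transcendental entire functions. The exponential maps $z\mapsto\lambda e^z$ were treated by Pfrang, Rothgang and Schleicher \cite{PRS}. They showed that such a map never has an invariant finite tree containing its post-singular set, that it does have a tree which is invariant up to homotopy, and that these \emph{Homotopy Hubbard Trees} classify the post-singularly finite exponential maps. They also asked which entire functions have a tree that is invariant as a set, and expected asymptotic values to be the only obstacle.

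Our combinatorial model, an \emph{abstract Hubbard Tree}, consists of a finite tree $H$ with a set $P$ of marked vertices, an infinite tree $G\supset H$, and a covering $G\to H$ that satisfies two expansion conditions (Definition~\ref{def:abstract}). It is \emph{reduced} if $P$ is the forward orbit of the singular values of this covering. The model determines a simply connected Riemann surface, and it is \emph{parabolic} or \emph{hyperbolic} according as this surface is the plane or the disk.

Only parabolic trees can come from entire functions. In order to treat all trees at once, let $\D_R=\{|z|<R\}$ for $0<R\le\infty$. We call a holomorphic map $f\colon\D_R\to\C$ \emph{post-singularly finite (psf)} if there is a finite set $P\subset\D_R$ with $f(P)\subset P$ such that $f$ is a covering of infinite degree over $\C\setminus P$. The smallest such set is the post-singular set $P(f)$. For $R=\infty$, these are exactly the post-singularly finite transcendental entire functions.

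\begin{Theorem}\leavevmode
\begin{enumerate}
\item Every psf map $f\colon\D_R\to\C$ has a Homotopy Hubbard Tree, unique up to isotopy relative to $P(f)$.
\item Every reduced abstract Hubbard Tree is realized by a psf map $f\colon\D_R\to\C$ with a prescribed marked vertex at the origin. This map is unique up to linear conjugation, and it is entire if and only if the tree is parabolic. In particular, affine conjugacy classes of psf transcendental entire functions correspond bijectively to isomorphism classes of reduced parabolic abstract Hubbard Trees.
\item A psf transcendental entire function $f$ has a finite tree $T\subset\C$ with $P(f)\subset T$ and $f(T)\subset T$ if and only if its Homotopy Hubbard Tree passes through no logarithmic singularity. In particular, such a tree exists whenever $f$ has no finite asymptotic value.
\end{enumerate}
\end{Theorem}

The condition in (3) says that no vertex of $G$ of infinite valence lies on $H$. It is strictly weaker than the absence of asymptotic values: the function $ze^{z+1}$ has the asymptotic value $0$, the post-singular set $\{-1,0\}$, and the invariant tree $[-1,0]$.

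The proof of (1) and (2) yields a characterization theorem for topological maps (Definition~\ref{def:top}) of either conformal type.

\begin{Thm}[Levy criterion without type hypothesis]\label{thm:levy}
For a topological map $(f,P)$, the following are equivalent:
\begin{enumerate}
\item[(i)] it has no Levy cycle;
\item[(ii)] it has a Homotopy Hubbard Tree;
\item[(iii)] it is Thurston equivalent to a psf holomorphic map $\D_R\to\C$ for some $R\le\infty$.
\end{enumerate}
\end{Thm}

\textit{Background and relevance.} Hubbard Trees were introduced in \cite{DH1}, and the classification of polynomials was carried out in \cite{BFH,P} on the basis of Thurston's theorem \cite{DH2}. The classification in \cite{PRS} rests on the analogue of that theorem for exponential maps \cite{HSS}.

Two general results have been obtained since. Pfrang \cite{Pf} proved existence and uniqueness of Homotopy Hubbard Trees for all psf entire functions, using the filaments of \cite{BR}; see also \cite{PPRS}. Thus for $R=\infty$ only the proof of part (1) is new. After partial results in \cite{Sh,Pr}, van Strien \cite{vS} recently proved that a topological map of parabolic type without Levy cycles is equivalent to a unique entire function. Thus the equivalence of (i) and (iii) in the parabolic case is due to him, and his theorem could replace our Theorem~\ref{thm:estimate} for parabolic trees. To our knowledge, the general classification by trees, all statements for hyperbolic type, and part (3) are new. Our proofs use neither \cite{Pf} nor \cite{vS}.

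Several tools come from the polynomial case. Our two expansion conditions are versions of those of Poirier \cite{P}. Lifting trees and their dual arc systems, and correcting a periodic tree by folding and collapsing edges, are ideas of Belk, Lanier, Margalit and Winarski \cite{BLMW}. Monotonicity of intersection numbers under lifting is used in \cite{BFH}. The principle that combinatorial expansion of a graph should control extremal length is taken from D.~Thurston's work on hyperbolic rational maps \cite{T}; extremal length is also central, in a different way, in \cite{vS}.

\medskip
\textit{Structure of the article.} Section~\ref{sec:background} collects topological facts, and Section~\ref{sec:trees} defines the trees. In Section~\ref{sec:unique} we show that every edge of a Homotopy Hubbard Tree is crossed by many independent lifted curves, and we deduce uniqueness. Section~\ref{sec:exist} constructs the tree for every map without Levy cycles. In Section~\ref{sec:class}, a length--area estimate for the same curves bounds the orbits of Thurston's pullback map, which gives the classification. Section~\ref{sec:strict} proves part (3), and Section~\ref{sec:outlook} lists some remaining questions.

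\medskip
\textit{Notation and terminology.} We write $f^n$ for the $n$-th iterate and $\D=\D_1$. Homeomorphisms and embeddings of surfaces preserve orientation. Isotopies are relative to $P$. The hyperbolic metric of a surface $X$ is $\rho_X$, and $\ell_\rho$ denotes length in a conformal metric $\rho$. For standard facts on curves and arcs in surfaces we refer to \cite{FM}.

\section{Background on post-singularly finite maps}\label{sec:background}

\begin{Def}[Topological maps and Thurston equivalence]\label{def:top}
A \emph{topological map} $(f,P)$ consists of a map $f\colon\C\to\C$ that is locally of the form $z\mapsto z^d$ in oriented topological charts, and a finite set $P$ with $f(P)\subset P$, such that $f$ is a covering of infinite degree over $\C\setminus P$. Two such maps are \emph{Thurston equivalent} if $\varphi_0\circ f=\tilde f\circ\varphi_1$ for homeomorphisms $\varphi_0,\varphi_1\colon(\C,P)\to(\C,\tilde P)$ that are isotopic relative to $P$.
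\end{Def}

We allow $P$ to be larger than the post-singular set. A psf map $f\colon\D_R\to\C$ is regarded as the topological map $f\circ\theta$, where $\theta\colon\C\to\D_R$ is a radial homeomorphism that is the identity on a disk containing $P$. The Thurston class does not depend on $\theta$.

The following facts are standard covering theory; compare \cite[Section~2]{MPR}. We have $|P|\ge2$, iterates of topological maps are topological maps, and isotopies lift. If a simply connected domain $V$ contains at most one point of $P$, then each component of $f^{-1}(V)$ is either mapped onto $V$ like $z\mapsto z^d$, or is a universal covering of the punctured disk $V\setminus P$. If $V$ is the exterior of a Jordan curve surrounding $P$, then each component of $f^{-1}(V)$ is a universal covering of $V$, called a \emph{tract}. In particular, such a curve has no closed lift.

For a connected finite graph $\Lambda\subset\C$, let $D(\Lambda)$ be the closed disk bounded by the outer boundary of a thin regular neighborhood of $\Lambda$.

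\begin{Lem}[Filling in]\label{lem:fill}
If $f$ is injective on $\Lambda$ and has no critical point on $\Lambda$, then $f$ maps $D(\Lambda)$ homeomorphically onto $D(f(\Lambda))$, for matching choices of the neighborhoods.
\end{Lem}
\begin{proof}
The map is injective on a neighborhood of $\Lambda$, and hence on $\partial D(\Lambda)$. Apply the argument principle.
\end{proof}

\begin{Def}[Levy cycles]
A \emph{Levy cycle} is a cyclic sequence of Jordan curves in $\C\setminus P$, each surrounding at least two points of $P$, such that each curve is isotopic to a degree one lift of the next.
\end{Def}

None of these curves surrounds all of $P$, so they have geodesic representatives in $X=\C\setminus P$. If $f$ is holomorphic, then $f^{-1}(X)$ is a proper subdomain of $X$, and a degree one lift of a geodesic is strictly shorter than the geodesic. Hence \emph{psf holomorphic maps have no Levy cycles}.

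\begin{remark}
One often requires the curves of a Levy cycle to be disjoint. This makes no difference to their existence. Intersection numbers do not increase under degree one lifting, so they are constant along a cycle. If the curves are in minimal position, $f$ is therefore injective on the union of their lifts. By Lemma~\ref{lem:fill}, the outer boundaries of the components of this union contain a cycle of disjoint curves.
\end{remark}

A \emph{line} is a copy of $\R$ that is properly embedded in $\C$ and avoids $P$. It is \emph{essential} if it separates $P$. We write $i(\alpha,\beta)$ for the geometric intersection number, and say that $\alpha$ and $\beta$ \emph{cross} if it is positive. Two disjoint essential lines are isotopic if and only if they induce the same partition of $P$.

The preimage of a line is a locally finite family of lines, its \emph{lifts}, and only finitely many of them are essential. Lifts of an inessential line are inessential, because a side without points of $P$ lifts homeomorphically. As $f$ is injective on every lift,
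\begin{equation}\label{eq:mono}
i(\alpha',\beta')\le i(\alpha,\beta)\qquad\text{for lifts $\alpha'$ of $\alpha$ and $\beta'$ of $\beta$.}
\end{equation}
An essential line is \emph{periodic} if it is isotopic to one of its own lifts under some iterate.

\begin{Def}[Cut systems]
A \emph{cut system} $A$ is a set of disjoint, pairwise non-isotopic essential lines such that each complementary component, or \emph{cell}, contains at most one point of $P$. Its \emph{pullback} $f^*A$ consists of one line from each isotopy class of essential lifts of lines of $A$.
\end{Def}

We consider cut systems up to isotopy. A cut system has at most $2|P|-3$ lines. The components of the preimages of cells under $f^n$ are the \emph{cells of level $n$}. Each contains at most one point of $P$, so $f^*A$ is again a cut system, and $(f^n)^*A=(f^*)^nA$. We call $A$ \emph{invariant} if $f^*A=A$, and \emph{periodic} if it is invariant under an iterate.

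\section{Homotopy Hubbard Trees}\label{sec:trees}

A \emph{plane tree} is a countable combinatorial tree together with a transitive permutation of the edges at each vertex, thought of as passing to the next edge counterclockwise. At a vertex of infinite valence, the edges are thus ordered like $\Z$. A \emph{corner} at a vertex is an edge at this vertex together with its successor. Finite subtrees inherit cyclic orders and are again plane trees. A \emph{covering} $F\colon G\to H$ of plane trees maps vertices to vertices and edges to edges, and commutes with the permutations. Its \emph{degree} at a vertex $x$ is $\val(x)/\val(F(x))\le\infty$.

\begin{Def}[Abstract Hubbard Trees]\label{def:abstract}
Consider a quadruple $(G,H,F,P)$ of the following kind:
\begin{itemize}
\item $H$ is a finite plane tree with at least one edge, and $P$ is a set of vertices of $H$ that includes all those of valence at most two;
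\item $G$ is an infinite plane tree containing a subdivision of $H$ as a plane subtree;
\item $F\colon G\to H$ is a covering with $F(P)\subset P$, the points of $P$ have finite degree, and all vertices of degree greater than one are mapped into $P$.
\end{itemize}
A \emph{Fatou vertex} is a periodic vertex whose cycle contains a vertex of degree greater than one. An edge or corner of $H$ is \emph{undivided} if it is also an edge or corner of $G$; it is then mapped to an edge or corner of $H$. It is \emph{periodic} if it belongs to a cycle of undivided edges or corners. The quadruple is an \emph{abstract Hubbard Tree} if
\begin{enumerate}
\item[(H1)] every periodic edge has a Fatou vertex as an endpoint, and
\item[(H2)] no corner at a Fatou vertex is periodic.
\end{enumerate}
It is \emph{reduced} if $P$ is the forward orbit of the images of the vertices of degree greater than one. An \emph{isomorphism} is an isomorphism of the plane trees $G$ that respects $H$, $F$ and $P$.
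\end{Def}

Now let $(f,P)$ be a topological map. A finite tree $H\subset\C$ is \emph{spanned by $P$} if it contains $P$ and all its endpoints lie in $P$. Its vertices are the points of $P$ and the branch points. Up to isotopy, such trees correspond bijectively to cut systems by duality: each vertex $v$ lies in its own cell $\Delta_v$, and each edge $e$ crosses a single line $\alpha_e$, once. The corners at $v$ correspond to the ends of $\Delta_v$ between consecutive sides.

Let $A$ be dual to $H$, and let $G_n$ be the plane tree dual to $f^{-n}(A)$. It consists of $f^{-n}(H)$ and one \emph{ideal vertex} for each cell of level $n$ on which $f^n$ has infinite degree. For an entire function, the ideal vertices of $G_1$ are the logarithmic singularities of $f^{-1}$ over finite values. The map $f^n$ induces a covering $G_n\to H$. Let $H_n$ be the subtree of $G_n$ spanned by $P$. Its edges are dual to the essential lines of $f^{-n}(A)$, so $H_n$ is a subdivision of the tree dual to $(f^n)^*A$.

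We call $H$ \emph{invariant up to homotopy} if $A$ is invariant. Equivalently, $H_1$ is isotopic to $H$ once its ideal vertices have been moved into their cells. In this case each $H_n$ is identified with a subdivision of $H$, and $f$ induces a quadruple $(G_1,H,F,P)$ as in Definition~\ref{def:abstract}. Its Fatou vertices are the points of the periodic critical orbits of $f$.

\begin{Def}[Homotopy Hubbard Trees]
A \emph{Homotopy Hubbard Tree} for $(f,P)$ is a tree spanned by $P$ that is invariant up to homotopy and satisfies (H1) and (H2). It \emph{passes through a logarithmic singularity} if $H_1$ contains an ideal vertex.
\end{Def}

\begin{remark}
For an exponential map, $G_1$ consists of copies of $H$, indexed by $\Z$ and attached to a single ideal vertex. There are no Fatou vertices, and (H1) is equivalent to expansivity in the sense of \cite{PRS}. So we recover the trees of that paper.
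\end{remark}

For an invariant tree, let $N_n(e)$ be the number of edges of $G_n$ in the edge $e$ of $H$, and let $M_n(c)$ be the number of corners of $G_n$ in a corner $c$ of $H$ at a point of $P$. Both numbers are non-decreasing in $n$. Hence $f$ and its iterates have the same periodic edges and corners, and each of (H1) and (H2) holds for $f$ if and only if it holds for an iterate.

\begin{Lem}[Growth]\label{lem:growth}
In a Homotopy Hubbard Tree, $M_n(c)\to\infty$ for every corner $c$ at a Fatou vertex. For every edge $e$, either $N_n(e)\to\infty$, or some $F^j(e)$ contains an edge with a Fatou endpoint.
\end{Lem}
\begin{proof}
If one of these sequences is constant from $n$ on, then the images of the pieces of level $n$ remain undivided under all iterates. They eventually reach a periodic edge or corner. Now apply (H1) or (H2).
\end{proof}

\section{Parallel barriers: uniqueness of the tree}\label{sec:unique}

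Let $H$ be a Homotopy Hubbard Tree with dual cut system $A$. For each corner at a Fatou vertex $v$, choose a \emph{leg}: an arc from $v$ to $\infty$ in $\Delta_v$ that leaves $v$ through this corner and meets $H$ only at $v$. We call the legs and the lines of $A$ \emph{strands}, and their lifts under $f^n$ \emph{strands of level $n$}. Around each $p\in P$ choose a small closed disk $B_p\subset\Delta_p$ that meets $H$ and the legs only in initial segments.

\begin{Def}[Barriers]
A \emph{barrier of level $n$} is a line of one of two kinds. It is either a lift under $f^n$ of a line of $A$, or it consists of two lifts of legs at a Fatou vertex $v$, without their parts over the interior of $B_v$, joined by an arc in $f^{-n}(\partial B_v)$. Barriers are \emph{independent} if no strand of level $n$ is used twice among them.
\end{Def}

The next lemma is the source of all estimates in this paper.

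\begin{Lem}[Parallel barriers]\label{lem:barriers}
For every $N$ and all sufficiently large $n$, each line of $A$ is isotopic to $N$ independent barriers of level $n$, each of which meets $H_n$ exactly once.
\end{Lem}
\begin{proof}
Call an edge $e$ \emph{good} if the assertion holds for $\alpha_e$. If $N_n(e)\to\infty$, then the lines dual to the edges of $H_n$ in $e$ show that $e$ is good.

Suppose that $e$ has a Fatou endpoint $v$. Each corner of $G_n$ at $v$ contains a lifted leg. By Lemma~\ref{lem:growth}, each corner of $H$ at $v$ contains at least $2N$ of them when $n$ is large. For $1\le i\le N$, join the $i$-th lifted leg to the left of $e$ to the $i$-th one to the right by the arc of the lifted circle that crosses $e$. This barrier lies in the level $n$ cell of $v$ and separates $v$ from some sides of that cell. Only one of these sides is essential, and it is isotopic to $\alpha_e$. So $e$ is good.

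Finally, suppose that $F^j(e)$ contains a good edge $e'$. Then $\alpha_e$ is isotopic to a lift of $\alpha_{e'}$ under $f^j$. Hence the barriers of level $n$ for $e'$ have lifts isotopic to $\alpha_e$, and these are independent barriers of level $n+j$. They meet $H_{n+j}$ only once, since edges of $H_{n+j}$ are mapped to edges of $H_n$. By Lemma~\ref{lem:growth}, all edges are good.
\end{proof}

\begin{Pro}[Periodic lines]\label{pro:periodic}
Let $A$ be dual to a Homotopy Hubbard Tree.
\begin{enumerate}
\item[(a)] No line of $A$ crosses a periodic line or a line of a periodic cut system.
\item[(b)] If $B$ is an invariant cut system none of whose lines crosses a periodic line, then $B\subset A$.
\end{enumerate}
\end{Pro}
\begin{proof}
(a) Represent a given line $\beta$ so that it avoids the disks $B_p$ and meets the strands in finitely many points, say $k$. A lift of $\beta$ under $f^n$ meets the strands of level $n$ in $k$ points, so it misses one of any $k+1$ independent barriers. By Lemma~\ref{lem:barriers}, for large $n$ no lift of $\beta$ under $f^n$ crosses a line of $A$. This implies (a).

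(b) By (a), we may represent $A\cup B$ by disjoint hyperbolic geodesics. Each line of $B\setminus A$ is isotopic to a lift of a line of $B$, and that line is not in $A$ because $f^*A=A$. So if $B\not\subset A$, there is a periodic line $\beta\in B\setminus A$. It lies in a cell $\Delta_v$.

For arbitrarily large $n$, the line $\beta$ has a lift $\beta'$ under $f^n$ isotopic to $\beta$. In a cell of level $n$ with no point of $P$ and at most two essential sides, every line is inessential or isotopic to a line of $A$. Therefore $\beta'$ lies in the level $n$ cell $\Delta'$ of a vertex of $H$. This vertex is $v$, since $\beta$ cannot be isotoped into any other cell of $A$. Thus $F^n(v)=v$.

Suppose that $v$ is a Fatou vertex. The line $\beta$ separates $v$ from $k\le\val_H(v)$ consecutive sides of $\Delta_v$, so $\beta'$ separates $v$ from $k$ consecutive sides of $\Delta'$. For large $n$, at most one of these is essential by Lemma~\ref{lem:growth}. Then $\beta'$ is inessential or isotopic to a line of $A$, a contradiction.

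Otherwise $f^n\colon\Delta'\to\Delta_v$ is a homeomorphism. All sides of $\Delta'$ are then essential, and $\Delta'$ is isotopic to $\Delta_v$. Hence lifting permutes the finitely many classes of essential lines in $\Delta_v$, and all these lines are periodic. But one of them crosses $\beta$. Indeed, each component of $\Delta_v\setminus\beta$ without a point of $P$ is bounded by at least two sides of $\Delta_v$, and so it has a corner between two such sides. If $v\notin P$, join two such corners across $\beta$ by a geodesic. If $v\in P$, take the geodesic from such a corner around $v$ and back. This contradicts the assumption on $B$.
\end{proof}

\begin{Thm}[Uniqueness of Homotopy Hubbard Trees]\label{thm:unique}
Any two Homotopy Hubbard Trees for a topological map are isotopic.
\end{Thm}
\begin{proof}
By Proposition~\ref{pro:periodic}, each of the two dual cut systems contains the other.
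\end{proof}

\section{Pulling back lines: existence of the tree}\label{sec:exist}

\begin{Pro}[Periodic cut systems]\label{pro:finite}
A topological map without Levy cycles has a periodic cut system.
\end{Pro}
\begin{proof}
Start with any cut system $A_0$ and set $A_n=(f^n)^*A_0$. We assume that the $A_n$ are pairwise distinct and construct a Levy cycle.

\step{Claim 1.} \emph{After passing to an iterate of $f$, there are non-critical fixed points $p\ne q$ in $P$ and arcs $a_0,a_1,\ldots$ from $p$ to $q$, otherwise disjoint from $P$, such that $a_{n+1}$ is a lift of $a_n$.}
\smallskip

Cells are polygons with at most one marked point. So the number of classes of lines that meet each line of a given cut system at most twice is bounded in terms of $|P|$. Hence there is a $k$ such that, for infinitely many $n$, some pair $(\alpha,\beta)\in A_n\times A_{n+k}$ has $i(\alpha,\beta)\ge3$. By \eqref{eq:mono} and K\"onig's lemma, there is an infinite sequence of such pairs $(\alpha_n,\beta_n)$, each consisting of lifts of the previous one. Dropping initial terms, we may assume that $i(\alpha_n,\beta_n)$ is constant.

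Put $\alpha_0,\beta_0$ in minimal position, and represent the other pairs by successive lifts. The number of intersection points cannot increase, so it is constant. Thus $f$ is injective on $\alpha_{n+1}\cup\beta_{n+1}$. Let $\Lambda_n$ be the union of the smallest subarcs of $\alpha_n$ and $\beta_n$ that contain $\alpha_n\cap\beta_n$, and let $D_n=D(\Lambda_n)$. By Lemma~\ref{lem:fill}, $f\colon D_{n+1}\to D_n$ is a homeomorphism.

Each of $\alpha_n,\beta_n$ meets $D_n$ in a single crosscut. Two crosscuts of a disk with at most one marked point can be isotoped, relative to the boundary, to meet at most twice. Therefore $|D_n\cap P|\ge2$. This number is non-increasing, so we may assume that $f\colon D_{n+1}\cap P\to D_n\cap P$ is always bijective. Join two points of $P$ by an arc in $D_0$ that avoids the others, and lift it to all $D_n$. The endpoints form infinite backward orbits in $P$, so they are periodic, and they are not critical. Passing to an iterate and to the corresponding subsequence proves the claim.

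\step{Claim 2.} \emph{Such a sequence of arcs gives a Levy cycle.}
\smallskip

Let $D_{n,k}=D(a_n\cup\dots\cup a_{n+k})$, formed with representatives in pairwise minimal position. By the bigon criterion, a Jordan curve that can be isotoped off each of these arcs can be isotoped off their union. So, up to isotopy, $D_{n,k}$ is the smallest disk that contains the arcs, and it does not depend on the representatives.

Inequality \eqref{eq:mono} also holds for the interior intersections of the arcs. Fix $k$. For large $n$, the numbers $i(a_{n+j},a_{n+l})$ with $0\le j,l\le k$ do not depend on $n$. Then the lifts of representatives in minimal position are again in minimal position, and $f$ is injective on their union. By Lemma~\ref{lem:fill}, $f$ maps a disk isotopic to $D_{n+1,k}$ homeomorphically onto $D_{n,k}$. Hence $|D_{n,k}\cap P|$ is eventually equal to a constant $s_k$.

We have $2\le s_k\le s_{k+1}\le|P|$, so $s_k=s_{k+1}$ for some $k$. For large $n$, the disks $D_{n,k}$ and $D_{n+1,k}$ lie in $D_{n,k+1}$ and contain the same points of $P$ as this disk. All three are therefore isotopic. So $\partial D_{n,k}$ is isotopic to a degree one lift of itself under our iterate, and the intermediate lifts form a Levy cycle of the original map.
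\end{proof}

\begin{Thm}[Existence of Homotopy Hubbard Trees]\label{thm:exist}
A topological map without Levy cycles has a Homotopy Hubbard Tree.
\end{Thm}
\begin{proof}
For a periodic cut system, (H1) and (H2) refer to any iterate that leaves it invariant.

\step{Claim 1.} \emph{A periodic cut system $A$ with the largest possible number of lines satisfies \textup{(H2)}.}
\smallskip

Suppose that $c$ is a periodic corner at a Fatou vertex $v$. Choose an iterate $g$ that leaves $A$ invariant and fixes $c$. As $g$ is critical at $v$ and $c$ is undivided, the two edges that form $c$ are distinct. Let $\beta\subset\Delta_v$ be the line that separates $v$ from the corner $c$ and the two adjacent sides. Then $A'=A\cup\{\beta\}$ is a cut system. Since $c$ is undivided and fixed, the lift of $\beta$ at $c$ is isotopic to $\beta$. Thus $A'\subset g^*A'$, and the successive pullbacks of $A'$ increase to a periodic cut system larger than $A$. This is a contradiction.

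\step{Claim 2.} \emph{If $A$ has the fewest lines among periodic cut systems satisfying \textup{(H2)}, then it satisfies \textup{(H1)}.}
\smallskip

Let $J$ be the union of the periodic edges without a Fatou endpoint, and suppose that $J\ne\emptyset$. Choose an iterate $g$ that leaves $A$ invariant and fixes all vertices of $J$. These vertices have degree one. For a component of $J$, let $W$ be the union of the closed cells of its vertices, and let $W'$ be the corresponding union of closed cells of $g^{-1}(A)$. Then $W'$ is isotopic to $W$, and $g\colon W'\to W$ is a homeomorphism fixing $W\cap P$. If $|W\cap P|\ge2$, a curve in $W$ surrounding these points would give a Levy cycle. Hence removing the lines dual to $J$ leaves a cut system $A'$.

The edges of $J$ are undivided and fixed, so $g^*A'\subset A'$. The successive pullbacks of $A'$ decrease to a periodic cut system smaller than $A$. Each side of the cell of a Fatou vertex is isotopic to a lift of such a side, so none of these sides is ever removed. The cells of the Fatou vertices are therefore unchanged, and (H2) still holds. This is a contradiction.
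\smallskip

By Proposition~\ref{pro:finite} and the two claims, some cut system $A$ is dual to a Homotopy Hubbard Tree for an iterate $f^m$. Every periodic line is a lift under $f$ of a periodic line. By Proposition~\ref{pro:periodic}(a) and \eqref{eq:mono}, no line of $f^*A$ crosses a periodic line. Part (b), applied to $f^m$, gives $f^*A\subset A$. Hence $A=(f^*)^mA\subset f^*A\subset A$, so $A$ is invariant under $f$.
\end{proof}

\section{Classification of post-singularly finite maps}\label{sec:class}

We first pass from abstract trees to topological maps, as is done for polynomials in \cite{BFH}.

\begin{Pro}[Trees determine topological maps]\label{pro:top}
Every abstract Hubbard Tree is induced by a Homotopy Hubbard Tree of a topological map. Every isomorphism between the abstract trees of two topological maps is induced by a Thurston equivalence.
\end{Pro}
\begin{proof}
Given $(G,H,F,P)$, embed $H$ into $\C$ respecting the cyclic orders, and choose a dual cut system. For each vertex $x$ of $G$, take the covering of $\overline{\Delta}_{F(x)}$ that is branched at $F(x)$ with the degree of $x$. If this degree is infinite, take the universal covering of $\overline{\Delta}_{F(x)}\setminus\{F(x)\}$. Label the sides by the edges at $x$, compatibly with their order and with $F$, and glue sides with equal labels. This gives a surface $S$ and a map $\pi\colon S\to\C$ that is a covering over $\C\setminus P$. As $G$ is a tree, $S$ is simply connected, so it is a topological plane. Draw $H\subset G$ in $S$, placing vertices of infinite degree anywhere in their pieces. The cyclic orders agree, so there is a homeomorphism $\iota\colon\C\to S$ that carries $H$ to this copy, vertex by vertex. Then $\pi\circ\iota$ is the required map.

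Given an isomorphism between the trees of $f$ and $\tilde f$, extend its restriction $H\to\tilde H$ to a homeomorphism $\varphi_0$ of $\C$ that matches the cut systems. The isomorphism $G_1\to\tilde G_1$ prescribes, cell by cell, a lift $\varphi_1$ with $\varphi_0\circ f=\tilde f\circ\varphi_1$. It agrees with $\varphi_0$ on $P$ and maps $H_1$ to $\tilde H_1$. So $\varphi_1$ is isotopic to a map that agrees with $\varphi_0$ on $H$, and hence to $\varphi_0$ by the Alexander trick.
\end{proof}

Let $\T$ be the Teichm\"uller space of $\C\setminus P$, with Teichm\"uller distance $d$. Every embedding $\varphi\colon\C\to\C$ restricts to a homotopy equivalence $\C\setminus P\to\C\setminus\varphi(P)$ and so defines a point $[\varphi]\in\T$. The same point is defined by any homeomorphism of $\C$ that agrees with $\varphi$ on a disk containing $P$.

Fix a topological map $(f,P)$ and a point $p_0\in P$. For a homeomorphism $\varphi$ of $\C$, the uniformization theorem gives a homeomorphism $\psi\colon\C\to\Omega\in\{\C,\D\}$ such that $\psi(p_0)=0$ and $\varphi\circ f\circ\psi^{-1}$ is holomorphic. It is unique up to a linear map. Since isotopies lift, $\sigma[\varphi]=[\psi]$ defines the \emph{pullback map} $\sigma\colon\T\to\T$.

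Any two choices of $\varphi$ differ by an isotopy and a quasiconformal map, and both lift. So $\Omega$ depends only on the Thurston class of $f$. We call $f$, and its abstract Hubbard Tree if it has one, \emph{parabolic} if $\Omega=\C$ and \emph{hyperbolic} if $\Omega=\D$.

\begin{remark}
Both types occur. Let $G$ be the trivalent tree, $H$ one of its edges, and $F$ the covering that fixes $H$. This abstract Hubbard Tree is hyperbolic, because no non-constant entire function has two values all of whose preimages are triple.
\end{remark}

The next lemma is well known for parabolic maps; see \cite[Propositions~2.22 and~2.24]{MPR}.

\begin{Lem}[The pullback map]\label{lem:sigma}\leavevmode
\begin{enumerate}
\item[(a)] If $\tau\ne\tau'$, then $d(\sigma\tau,\sigma\tau')<d(\tau,\tau')$.
\item[(b)] For every embedding $\varphi$ and every $n$, there is an embedding $\psi$ with $[\psi]=\sigma^n[\varphi]$ such that $\varphi\circ f^n\circ\psi^{-1}$ is holomorphic on $\psi(\C)$.
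\item[(c)] If $\sigma$ has a fixed point, then $f$ is Thurston equivalent to a psf map $\D_R\to\C$ with $p_0$ corresponding to $0$. This map is unique up to linear conjugation.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The Teichm\"uller map from $\tau$ to $\tau'$, with quadratic differential $q$, lifts to a self-map of $\Omega$ that fixes $0$ and has the same dilatation. If $\Omega=\D$, extend it to $\C$ by reflection. This proves the weak inequality. In case of equality, the lift is extremal, so it is a Teichm\"uller map with an integrable differential $q'$. Comparing Beltrami coefficients, the pullback of $q$ to $\Omega$ is a constant multiple of $q'$. This is impossible, because $f$ has infinite degree and the pullback has infinite area.

(b) By induction, it suffices to treat $n=1$. Write $\varphi=\varphi'\circ e$, where $\varphi'$ is a homeomorphism and $e$ is an embedding that is the identity on a round disk about $0$ containing $P$. The embeddings $e_t(z)=e(tz)/t$ connect $e_0=\mathrm{id}$ to $e$ relative to $P$. They lift to embeddings $\tilde e_t$ with $\tilde e_0=\mathrm{id}$ and $f\circ\tilde e_t=e_t\circ f$. Take $\psi=\psi'\circ\tilde e_1$, where $\psi'$ is the uniformizing map for $\varphi'$.

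(c) At a fixed point, normalize $\varphi$ by an affine map so that $\varphi$ and $\psi$ agree on $P$ and define homotopic markings. Then $\varphi\circ f\circ\psi^{-1}$ is the required map. Conversely, every such realization gives a fixed point, and by (a) there is only one. After a linear conjugation and an isotopy, two realizations thus have the form $\varphi\circ f\circ\psi_j^{-1}$ with $\psi_1=\psi_2$ on $P$. Then $\psi_2\circ\psi_1^{-1}$ is a conformal map $\D_{R_1}\to\D_{R_2}$ that fixes $0$ and another point, so it is the identity.
\end{proof}

Let $\tau_0=[\mathrm{id}]$, and let $K(\tau)\ge1$ be the dilatation of the Teichm\"uller map from $\tau_0$ to $\tau$. We use two classical facts on the extremal length of a non-trivial, non-peripheral simple closed curve $\gamma$. The first is Kerckhoff's formula \cite{K,GM},
\begin{equation}\label{eq:kerckhoff}
K(\tau)=\sup_\gamma\frac{\Ext_\tau(\gamma)}{\Ext_{\tau_0}(\gamma)}.
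\end{equation}
The second, due to Jenkins and Strebel \cite{St}, is that the surface $\tau$ carries a holomorphic quadratic differential $q$ of area one such that $\Ext_\tau(\gamma)^{1/2}$ is the infimum of the $|q|^{1/2}$-lengths of the curves homotopic to $\gamma$.

\begin{Thm}[Contraction far from the base point]\label{thm:estimate}
If $(f,P)$ has a Homotopy Hubbard Tree, then there are $n\ge1$ and $C_0$ such that
\[
K(\sigma^n\tau)\le\tfrac12K(\tau)+C_0\qquad\text{for all }\tau\in\T.
\]
\end{Thm}

The idea is that the strands have length about $\sqrt K$ on the surface $\tau$. Their lifts share a fixed amount of area, so one of $N$ independent barriers has a compact part of length about $\sqrt{K/N}$. Its ends can then be connected to $\infty$ at a cost of order $K^{1/4}$, whatever the shape of the tracts.

\begin{proof}
We may assume $|P|\ge3$, since otherwise $\T$ is a point. Take the tree, the strands and the disks $B_p$ piecewise smooth. Add a disk $B_\infty$ around $\infty$ that misses $H$ and the other disks and meets the strands only in their ends. Let $\Sigma$ be the finite graph formed by the circles $\partial B_p$, for $p\in P\cup\{\infty\}$, and by the parts of $H$ and of the strands outside these disks. Constants called $C$ depend only on these choices.

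Let $N$ be an integer, to be fixed at the end. By Lemma~\ref{lem:barriers}, choose $n$ and $N$ independent barriers of level $n$ for each line of $A$. The graph $f^{-n}(\Sigma)$ is connected, because $\Sigma$ carries the fundamental group of $\C\setminus P$. Choose a finite connected subgraph $Z\subset f^{-n}(\Sigma)$ that contains
\begin{itemize}
\item the parts of the chosen barriers outside the tracts over $B_\infty$,
\item the lifts of one turn of $\partial B_\infty$, in both directions, from the endpoints of these parts, and
\item a loop around each point of $P$.
\end{itemize}
Constants called $C_n$ may also depend on $N$, $n$, the barriers and $Z$.

Fix $\tau$, put $K=K(\tau)$, and let $\varphi$ be the Teichm\"uller map representing $\tau$. Take $\psi$ from Lemma~\ref{lem:sigma}(b), and set
\[
g=\varphi\circ f^n\circ\psi^{-1},\qquad X=\C\setminus\varphi(P),\qquad X'=g^{-1}(X),\qquad Y=\C\setminus\psi(P).
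\]
Then $X'\subset Y$, and $g\colon X'\to X$ is a covering. Let $q$ be any holomorphic quadratic differential of area one on $Y$, and let $\rho=|q|^{1/2}$. We will show that each line of $A$ is properly homotopic in $Y$, via the marking $\psi$, to a path of $\rho$-length at most
\begin{equation}\label{eq:b}
b=C\sqrt{K/N}+C_nK^{1/4}.
\end{equation}

\step{Step 1: a short copy of $\Sigma$.} Define metrics on $X$ by
\[
\rho_*(w)^2=\sum_{g(z)=w}\frac{\rho(z)^2}{|g'(z)|^2},\qquad \mu^2=\rho_*^2+\rho_X^2 .
\]
The area of $\mu$ is at most $1+2\pi(|P|-1)$. Fix a small $\delta>0$, and let $V$ be the $\delta$-neighborhood of $\Sigma$. Since $\|D\varphi\|^2\le K\det D\varphi$, the Cauchy--Schwarz inequality gives
\[
\int_{|t|<\delta}\ell_\mu\bigl(\varphi(\Sigma+t)\bigr)\,d\mathrm{Area}(t)\le C\int_V(\mu\circ\varphi)\,\|D\varphi\|\,d\mathrm{Area}\le C\sqrt K .
\]
Each $\Sigma+t$ is isotopic to $\Sigma$. Change $\varphi$ by such an isotopy and $\psi$ by its lift, which leaves $g$ unchanged. We may thus assume $\ell_\mu(\varphi(\Sigma))\le C\sqrt K$.

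For $p\in P\cup\{\infty\}$, let $W_p$ be the interior of $\varphi(B_p)$, and let $z_p\colon W_p\to\D$ be a Riemann map vanishing at $\varphi(p)$. By Cauchy--Schwarz, there is a radius $r_p$ of $W_p$ whose part $\{|z_p|\ge1/2\}$ has $\mu$-length at most $C$. For each strand $s$, extend the arc $\varphi(s\cap\Sigma)$ at both ends, first along $\partial W_p$ by less than one turn and then along $r_p$ up to $|z_p|=1/2$. The resulting path $\bar s$ has $\mu$-length at most $C\sqrt K$.

\step{Step 2: a short barrier.} Fix a line of $A$. Its $N$ barriers use at most $2N$ distinct strands of level $n$, and these determine distinct lifts of the paths $\bar s$ under $g$. Distinct lifts of a path pass through distinct points of every fiber. By Cauchy--Schwarz, the total $\rho$-length of all these lifts is therefore at most
\[
\sqrt{2N}\sum_s\ell_{\rho_*}(\bar s)\le C\sqrt{NK}.
\]
Choose a barrier $\beta$ whose one or two lifts have total length at most $C\sqrt{K/N}$.

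If $\beta$ has two legs, we join the two lifts, in the homotopy class given by $\beta$, by a path over the circle $|z_v|=1/2$. This path covers the circle at most $C_n$ times. On disks of radius $1/4$ centered on the circle, the branches of $(z_v\circ g)^{-1}$ are univalent. The mean value inequality bounds the coefficient of $q$ in these coordinates by $16/\pi$. So the joining path has length at most $C_n$.

At each of its two ends, we continue the path along the lift of the rest of $r_\infty$. We call the full lift of $r_\infty$ a \emph{tail}. It lies in a tract and starts at a point of $\psi(Z)$.

\step{Step 3: a short curve around $\psi(Z)$.} In the hyperbolic metric of $X'$, the graph $\psi(Z)$ has length at most $C_n\sqrt K$. So its $1$-neighborhood, which is relatively compact in $X'$, has area at most $C_n\sqrt K$. Choose a smooth function $\chi$ on $X'$ with $\chi\le0$ on $\psi(Z)$, with $\chi\ge1$ outside this neighborhood, and with hyperbolic gradient at most $2$. The coarea formula and Cauchy--Schwarz give
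\[
\int_0^1\ell_\rho(\{\chi=t\})\,dt\le C_nK^{1/4}.
\]
A suitable regular level set therefore contains a Jordan curve $\Gamma$ that surrounds $\psi(Z)$, lies within distance $1$ of it, and has $\ell_\rho(\Gamma)\le C_nK^{1/4}$.

The curve $\Gamma$ can be joined to $\infty$ in its exterior by a path of length at most $C$. Indeed, write $q=Q(z)\,dz^2$ in a Riemann coordinate $z\in\D$ of the exterior that vanishes at $\infty$. As $\Gamma$ surrounds $\psi(P)$, the function $zQ(z)$ is holomorphic. So $I(r)=\int_0^{2\pi}r|Q(re^{i\vartheta})|\,d\vartheta$ is non-decreasing, and $\int_0^1I\le1$. In particular $I\le2$ on $(0,1/2]$. The mean length of a radius is thus at most $C\int_0^1(I(r)/r)^{1/2}\,dr\le C$.

\step{Step 4: the tails reach $\Gamma$ quickly.} The coordinate $\zeta=-\log(z_\infty\circ g)$ identifies a tract with the right half plane, and a tail with a half line $\{x+iy_0:x>0\}$. Write $q=Q(\zeta)\,d\zeta^2$. The mean value inequality on the disks of radius $x/2$ about $x+iy_0$ and Fubini's theorem give $\int_0^\infty x\,|Q(x+iy_0)|\,dx\le C$. By Cauchy--Schwarz, for $x_1\ge2$ the part $\log2\le x\le x_1$ of the tail has $\rho$-length at most $C(\log x_1)^{1/2}$.

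Lift the inclusion of $W_\infty\setminus\{\infty\}$ to the covering $\D\setminus\{0\}\to X$ associated with the cusp at $\infty$. By the Schwarz lemma, a point with $|z_\infty|=e^{-x}$ has modulus at most $e^{-x}$ there. For $x>2\pi$, it therefore lies in the cusp, at distance at least $\log(x/2\pi)$ from the horocycle of length one. The connected graph $\varphi(\Sigma)$ is not contained in this cusp and has hyperbolic length at most $C\sqrt K$. So there is an $x_1\ge2$ with $\log x_1\le C\sqrt K$ such that the part $x\ge x_1$ of the tail has distance greater than $1$ from $\psi(Z)$.

This part misses $\Gamma$ and leaves every compact subset of the simply connected domain $\psi(\C)$, so it lies outside $\Gamma$. The tail starts inside $\Gamma$. Hence it meets $\Gamma$ after an additional length of at most $CK^{1/4}$.

Cut both tails where they first meet $\Gamma$, and continue along $\Gamma$ and along the path to $\infty$ from Step~3. The total length is bounded by \eqref{eq:b}. The homotopy class is that of $\beta$. Indeed, the ends were changed only within the unbounded component of $\C\setminus\psi(Z)$, which contains the open tracts and $\Gamma$. This component is a punctured disk at $\infty$ without marked points, in which all paths from a given point to $\infty$ are properly homotopic.

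\step{Step 5: conclusion.} The simple closed geodesics of $\C\setminus P$ lie in a fixed compact set. So each simple closed curve $\gamma$ in \eqref{eq:kerckhoff} is homotopic to a curve that crosses $H$ in $k$ points, where $k$ is at most $C$ times the geodesic length. Hence $k^2\le C\Ext_{\tau_0}(\gamma)$.

As $\C\setminus H$ is a punctured disk, $\gamma$ is homotopic to a loop that runs along $k$ lines of $A$ and passes from each to the next near $\infty$. In $Y$, replace these lines by the paths just constructed and slide the connecting arcs to $\infty$. Their lengths tend to zero, because $q$ has at most a simple pole there. Taking for $q$ the Jenkins--Strebel differential of $\gamma$, we get
\[
\Ext_{\sigma^n\tau}(\gamma)\le k^2b^2\le Cb^2\Ext_{\tau_0}(\gamma).
\]
By \eqref{eq:kerckhoff} and \eqref{eq:b}, $K(\sigma^n\tau)\le CK/N+C_n\sqrt K$. Here $C$ does not depend on $N$, so we may take $N\ge4C$. Since $C_n\sqrt K\le K/4+C_n^2$, the theorem follows.
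\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levy}]
We saw in Section~\ref{sec:background} that (iii) implies (i), and (i) implies (ii) by Theorem~\ref{thm:exist}. Assume (ii). By Theorem~\ref{thm:estimate}, the orbit of $\tau_0$ under $\sigma$ has compact closure. The function $d(\tau,\sigma\tau)$ attains its minimum on this invariant set, and the minimum is zero by Lemma~\ref{lem:sigma}(a). Now (iii) follows from Lemma~\ref{lem:sigma}(c).
\end{proof}

\begin{proof}[Proof of the Main Theorem, parts (1) and (2)]
Part (1) follows from Theorems~\ref{thm:levy} and~\ref{thm:unique}. The singular values of a psf map are the images of the vertices of degree greater than one. So its abstract tree is reduced exactly when $P=P(f)$, and by uniqueness this tree is a conjugacy invariant.

Given an abstract Hubbard Tree and $p_0\in P$, Proposition~\ref{pro:top} provides a topological map, and the preceding proof realizes it with $p_0$ at the origin. The realization is entire exactly in the parabolic case. Any two realizations are Thurston equivalent by Proposition~\ref{pro:top}, hence linearly conjugate by Lemma~\ref{lem:sigma}(c). For entire functions, a translation moves any marked point to the origin, which gives the stated bijection.
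\end{proof}

\section{Invariant trees: removing the homotopy}\label{sec:strict}

In this section $f$ is a psf transcendental entire function, $P=P(f)$ and $X=\C\setminus P$. Every periodic point of $f$ is repelling or superattracting \cite[Section~2]{PPRS}. Part (3) of the Main Theorem follows from Proposition~\ref{pro:necessary} and Theorem~\ref{thm:strict}.

\begin{Pro}[Invariant trees are Homotopy Hubbard Trees]\label{pro:necessary}
Let $T\supset P$ be a finite tree in $\C$ with $f(T)\subset T$. Then the subtree $H$ spanned by $P$ is forward invariant. It is a Homotopy Hubbard Tree and passes through no logarithmic singularity.
\end{Pro}
\begin{proof}
If $f(H)\not\subset H$, then the tree $f(H)\subset T$ has an endpoint $f(z)\notin H$ with $z\in H$. But $f(z)\notin P$, so $z$ is neither critical nor an endpoint of $H$, a contradiction. Thus $H\subset f^{-1}(H)$. So $H_1=H$, and $H_1$ has no ideal vertex.

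A periodic edge is mapped homeomorphically onto itself by an iterate that fixes its endpoints. This iterate has finitely many fixed points on the edge. Between two consecutive ones, all orbits converge to one of the two. That point is not repelling, so it is a Fatou vertex. This proves (H1).

Suppose that $f^n$ fixes a periodic corner at a Fatou vertex $v$. Let $S$ be the component of $\Delta_v\setminus H$ at this corner. As the corner is undivided, the lift of $S$ at this corner agrees with $S$ near $v$. So for a small B\"ottcher disk $V$ around $v$, the map $f^n$ sends $S\cap V$ injectively into itself. But there is no open set on which all iterates of $z\mapsto z^d$, $d\ge2$, are injective. This proves (H2).
\end{proof}

For the converse, we will show that the trees $H_n$ converge. The usual orbifold metric is not available, because $f$ may have asymptotic values or unbounded local degrees over repelling points of $P$. We use barriers to keep the trees away from the corresponding preimages. Away from $P$, the following standard estimate suffices; compare \cite[Lemma~5.1]{R}.

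\begin{Lem}[Hyperbolic expansion]\label{lem:expand}
In the metric $\rho_X$, we have $\|Df\|>1$ on $f^{-1}(X)$. For every open set $V\supset P$, the infimum of $\|Df\|$ on $f^{-1}(\C\setminus V)$ is greater than one.
\end{Lem}
\begin{proof}
With $X'=f^{-1}(X)$, we have $\|Df\|=\rho_{X'}/\rho_X>1$, so we only have to consider $z\to\infty$. Loops around $\infty$ have no closed lifts. Hence the injectivity radius of $X'$ is bounded below on $f^{-1}(\C\setminus V)$. Since $X'$ omits $P$, Koebe's theorem gives $\rho_{X'}(z)\ge c/|z|$ for large $z$ in this set, whereas $\rho_X(z)=o(1/|z|)$.
\end{proof}

\begin{Thm}[Existence of invariant trees]\label{thm:strict}
If the Homotopy Hubbard Tree $H$ of $f$ passes through no logarithmic singularity, then there is a finite tree $T\supset P$ in $\C$ with $f(T)\subset T$.
\end{Thm}
\begin{proof}
By the theorems of Koenigs and B\"ottcher, there are local coordinates $z_p$ at the points $p\in P$ such that $z_{f(p)}\circ f=\lambda_pz_p^{d_p}$. We can arrange that $\lambda_p=1$ for $p$ in the Fatou set and $|\lambda_p|>1$ for $p$ in the Julia set.

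\step{Step 1: the isotopy.} Choose $H$ piecewise smooth and radial near $P$ in these coordinates. Then $H_1\subset\C$ has the same properties. Choose a piecewise smooth isotopy $h_t\colon H\to\C$, $0\le t\le1$, from the inclusion to a homeomorphism onto $H_1$, which near $P$ only rotates the radial segments. Put $F=f\circ h_1\colon H\to H$.

We can arrange that $h_t$ is stationary near the Fatou vertices. For an edge germ $e$ at a Fatou vertex $v$, let $\delta(e)\in\R$ be its total rotation. Rotating the germs of $H$ by real angles $s(e)$ rotates those of $H_1$ by $s(F(e))/d_v$. So we need a solution of
\[
s(e)=\delta(e)+s(F(e))/d_v
\]
that keeps the germs distinct and in order. Iterate the right-hand side, starting from $s=0$. This converges, because each Fatou cycle has degree greater than one. The $n$-th iterate turns the germs of $H$ into those of $H_n$, so all corners have non-negative angles in the limit. The limiting angle of a corner $c$, multiplied by the local degree of $f^n$, is the sum of the limiting angles of $M_n(c)$ consecutive corners at $f^n(v)$. By Lemma~\ref{lem:growth}, this sum is at least $2\pi$ for large $n$. So all angles are positive. After rotating by $s$ we have $\delta=0$, and the isotopy can be made stationary near the Fatou vertices.

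Lifting extends the isotopy to all $t\ge0$, with
\[
f\circ h_{t+1}=h_t\circ F\qquad\text{and}\qquad h_n(H)=H_n .
\]
We call $t\mapsto h_t(x)$ the \emph{trace} of $x$. The non-constant traces over $[0,1]$ have uniformly bounded $\rho_X$-length, and hence so do those over $[n,n+1]$.

Replacing $h_t$ by $h_{t+k}$ and $H$ by $H_k$, we may assume that the isotopy is stationary near all points of $P$ in the Fatou set. Let $U$ be the union of small disks $\{|z_p|<r\}$ around these points, so that $f(U)\subset U$. For small $r$,
\begin{equation}\label{eq:U}
h_t=h_0\text{ on }H\cap U\qquad\text{and}\qquad h_t(H\setminus U)\cap U=\emptyset
\end{equation}
holds for $t\le1$, and then by lifting for all $t$.

Choose strands for $H$ such that the lines avoid $\overline U$ and the legs meet $U$ only in radii, and take $B_v\subset U$ for each Fatou vertex $v$. We also require that $f$ be bounded on the strands. This is achieved by letting their ends run along lifts of large circles.

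\step{Step 2: traces cross few barriers.} We show that there is a constant $c_*$ with the following property.
\begin{itemize}
\item[($\dagger$)] If $F^n(x)\notin U$ and $t\ge n$, then $h_n(x)$ and $h_t(x)$ are joined by a path that meets at most $c_*$ members of any independent family of barriers of level $n$.
\end{itemize}

Let $\eta$ be a path in $X\setminus U$, and lift it to the universal covering of $X$. For a strand $s$, let $c_s(\eta)$ be the number of lifts of $s$ that separate the endpoints of the lifted path or contain one of them. Then $c(\eta)=\sum_sc_s(\eta)$ is the least number of intersections with strands in the homotopy class of $\eta$. This minimum is attained by a path outside $U$.

Let $N$ be twice the number of strands. By Lemmas~\ref{lem:growth} and~\ref{lem:barriers}, there is a $j$ such that each strand $s$ is isotopic to $N$ curves $s_1,\dots,s_N$ of level $j$: independent barriers if $s$ is a line, and distinct lifted legs if $s$ is a leg. Along the ends of $s_i$ at $\infty$ we have $f\to\infty$, so these ends are eventually disjoint from $s$. Hence there is a proper homotopy in $X$ from $s$ to $s_i$ that passes through each point outside $U$ a bounded number of times: near $\infty$ it can be taken to be a rotation by a bounded angle in suitable topological polar coordinates. If a lift of $s$ separates two points that are missed by the lifted homotopy, then so does the corresponding lift of $s_i$. Therefore every path $\eta'$ in $X\setminus U$ meets $s_i$ at least $c_s(\eta')-C$ times, with $C$ independent of $\eta'$.

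Now let $\eta$ be minimal in its class, and let $\eta'$ be a lift of $\eta$ under $f^j$. It avoids $f^{-j}(U)$ and meets the strands of level $j$ exactly $c(\eta)$ times. So $N(c_s(\eta')-C)\le c(\eta)$. Summing over $s$ gives
\begin{equation}\label{eq:coarse}
c(\eta')\le\tfrac12c(\eta)+C',
\end{equation}
and by homotopy lifting this holds whether or not $\eta$ is minimal.

For $x\in H\setminus(U\cup P)$, let $\eta_t(x)$ be the trace over $[0,t]$. The numbers $c(\eta_t(x))$ with $t\le j$ are uniformly bounded, by compactness and because there are no strands near $P\setminus U$. The path $\eta_{j+t}(x)$ is $\eta_j(x)$ followed either by a constant path or by a lift of $\eta_t(F^j(x))$. By \eqref{eq:coarse} and induction, all $c(\eta_t(x))$ are bounded by a constant $c_*$. Lifting a minimal representative of $\eta_{t-n}(F^n(x))$ under $f^n$ proves ($\dagger$). If $F^n(x)\in P\setminus U$, the constant path will do.

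\step{Step 3: the trees avoid the other preimages of $P$.} Choose $m$ and $c_*+1$ barriers of level $m$ for each edge, as in Lemma~\ref{lem:barriers}. Let $V$ be a union of small disks around the points of $P\setminus U$ that miss these barriers. We claim that, for $t\ge m+1$, every component $V'$ of $f^{-1}(V)$ that meets $h_t(H)$ contains a vertex of $H_1$ lying over $P$.

The component $V'$ belongs to a vertex $y$, possibly ideal, of the preimage tree $G'$ of $H_m$ under $f$. The trees $H_1$ and $H_{m+1}\subset G'$ contain the same points of $f^{-1}(P)$. Suppose that $y\notin H_{m+1}$, and let $e'$ be the edge of $G'$ at $y$ that points towards $H_{m+1}$. The barriers for the image of $e'$ lift to $c_*+1$ independent barriers of level $m+1$ that cross $G'$ once, in $e'$. They miss $V'$, so they separate $V'$ from $H_{m+1}$. By ($\dagger$) and \eqref{eq:U}, no point $h_t(x)$ with $t\ge m+1$ lies in $V'$. This proves the claim.

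\step{Step 4: convergence.} For $p\in P\setminus U$, choose $\varepsilon_p>0$ with $\varepsilon_p=d_p\varepsilon_{f(p)}$. This is possible because the cycles in $P\setminus U$ contain no critical point. Take these numbers so small that $\deg(y)\,\varepsilon_{f(y)}\le1/2$ for the finitely many vertices $y$ of $H_1$ over $P\setminus U$. Near $p$, put $u=|z_p|^{\varepsilon_p}$. Then $u\circ f\ge\kappa_0u$ near $P\setminus U$ for some $\kappa_0>1$. For a large constant $a$, let $w=\min(1,au)$ near $P\setminus U$ and $w=1$ elsewhere, and set $\mu=w\rho_X$.

We claim that there is a $\kappa>1$ such that
\begin{equation}\label{eq:expand}
\|Df(z)\|_\mu\ge\kappa\qquad\text{whenever }z\in h_t(H),\ t\ge m+1,\ f(z)\notin U\cup P .
\end{equation}
If $w(f(z))=1$, this follows from Lemma~\ref{lem:expand} and $w(z)\le1$. Otherwise, by Step~3, $z$ is close to a vertex $y$ of $H_1$, and arbitrarily close if $a$ is large. If $y\in P$, then $w(f(z))\ge\kappa_0w(z)$, and $f$ does not contract $\rho_X$. If $y\notin P$, put $\epsilon=|z-y|$. Then $w(f(z))\ge c\,\epsilon^{1/2}$, and the derivative in the metric $\rho_X$ is at least $c/(\epsilon\log(1/\epsilon))$, with $c>0$ independent of $a$. The product exceeds $2$ for large $a$. This proves \eqref{eq:expand}.

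By \eqref{eq:U} and \eqref{eq:expand}, the traces over $[n,n+1]$ have $\mu$-length $O(\kappa^{-n})$, uniformly in $x$. The metric $\mu$ is complete at $\infty$ and dominates a multiple of the Euclidean metric on bounded sets. Hence $h_t$ converges uniformly to a continuous map $h\colon H\to\C$ that fixes $P$ and satisfies $f\circ h=h\circ F$.

\step{Step 5: the limit is a tree.} It suffices to show that $h$ has connected fibers, since $T=h(H)$ is then a finite tree. Suppose that $h(x)=h(y)$ with $x\ne y$.

Let $O=\bigcup_nF^{-n}(H\cap U)$, an increasing union. By \eqref{eq:U}, a point lies in $O$ if and only if the orbit of its image under $h$ meets $U$. On $F^{-n}(H\cap U)$ we have $h=h_n$, which is injective. Hence $x,y\notin O$.

For every $n$, a small disk around $h(x)$ meets at most one strand of level $n$ and misses $f^{-n}(B_v)$ for all Fatou vertices $v$. By ($\dagger$), at most $2c_*+1$ independent barriers of level $n$ separate $h_n(x)$ from $h_n(y)$. This has two consequences for the arc $[x,y]\subset H$.

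First, $h_n([x,y])$ contains at most $2c_*+1$ edges of $H_n$. So only finitely many points of $[x,y]$ are ever mapped to vertices by the iterates of $F$.

Second, $[x,y]$ misses $O$. Otherwise it meets a component of some $F^{-n}(H\cap U)$. This component is an open star that contains neither $x$ nor $y$, so $[x,y]$ passes through its center $z$. Some iterate of $F$ maps $z$ to a Fatou vertex, and maps the germ of $[z,y]$ to the germ of an edge $e$ there. Lift to $z$ the two-legged barriers for $e$ from the proof of Lemma~\ref{lem:barriers}. Each lift crosses the tree of its level once, at a point that is joined to $z$ within $O$ in the direction of $y$, and thus lies between $z$ and $y$. This gives arbitrarily many independent separating barriers, a contradiction.

So $[x,y]$ is a finite union of arcs $I$, each of which is mapped by every $F^n$ injectively into an edge and outside $U$. Then $f^n$ maps $h_{m+n}(I)$ injectively into $H_m\setminus U$, which has finite $\mu$-length because it is radial near $P$. By \eqref{eq:expand}, the length of $h_{m+n}(I)$ tends to zero. Thus $h$ is constant on each $I$, and hence on $[x,y]$.
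\end{proof}

\section{Outlook}\label{sec:outlook}

Conditions (H1) and (H2) involve only the finite tree $H$ and the way it is divided in $G$. The rest of $G$ plays no role in the existence of a realization, but it decides whether the realization is entire. Recognizing the type from $G$ is the classical type problem for surfaces with finitely many singular values, to which we add nothing; see \cite{D} for a criterion in terms of random walks.

When the Homotopy Hubbard Tree passes through a logarithmic singularity, one may still look for an invariant tree in a completion of the plane that contains all iterated singularities. We have not constructed such a tree. Our methods also do not cover meromorphic functions with poles, since Lemma~\ref{lem:fill} and the duality between trees and lines depend on $\infty$ being omitted. It would be interesting to find a substitute for barriers in that setting.

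\end{document}
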